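\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Positivity of local periods]{The positivity of local periods of unitary representations of $p$-adic groups}
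\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hermitian form obtained by integrating the matrix coefficients of a unitary representation of a reductive $p$-adic group over a reductive subgroup $H$, or over a subgroup $HN$ against a nondegenerate character of a unipotent group $N$. We show that this form is positive semidefinite whenever it converges, with no hypothesis of temperedness. In particular, Li's positivity conjecture for theta lifts holds over $p$-adic fields, for exceptional dual pairs as well as classical ones.
\end{abstract}
\keywords{Local periods, unitary representations, signatures, theta correspondence}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of main results}

Let $(\pi,V)$ be a unitary admissible representation of a reductive $p$-adic group $G$, and let $H$ be a reductive subgroup over which all matrix coefficients of $\pi$ are integrable. The \emph{local period}
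$$\cP(v,w)=\int_H\la\pi(h)v,w\ra\,dh$$
is then a Hermitian form on the space of coinvariants $V_H$, invariant under the centralizer of $H$.

Our aim is to show that this form is always positive. The question comes from the theta correspondence, where $\cP$ is the natural candidate for the inner product on a theta lift. Jian-Shu Li proved positivity in the stable range in \cite{Li1}. He conjectured that it holds for every dual pair and every unitary representation for which the integrals converge (\cite{Li2}; see also \cite{Cha}). Hongyu He proved this for real dual pairs under size and growth conditions in \cite{He1}, and took up the question for general groups in \cite{He2}. Other cases are due to Harris, Li and Sun \cite{HLS}, to Ichino and Ikeda \cite{II}, and to Sakellaridis and Venkatesh \cite[\S6]{SV}. Outside the stable range, these results need $\pi$ to be tempered or its restriction to $H$ to split as a tensor product with a tempered factor.

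Positivity is not a formal consequence of unitarity. A non-amenable group carries integrable positive definite functions with negative integral, and in \S\ref{example} we find one among the matrix coefficients of an irreducible unitary representation. A proof must therefore use the integrability of \emph{all} the coefficients.

Our proof has two parts. The first is a resolution of the identity of $V$, indexed by the cells of a subdivision of the building of $H$. It shows that suitable finite matrices $a$ of matrix coefficients satisfy a convolution identity $a=aba$. The second is a deformation of Hermitian forms. It shows that a matrix satisfying such an identity is positive on the whole unitary dual of $H$ as soon as it is positive on the tempered dual.

Since no model of $\pi$ is used, the result applies to exceptional theta correspondences too. For example, the lift from $G_2$ to $F_4$ of every nontrivial irreducible unitary representation has an invariant inner product (Corollary \ref{g2f4}).

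We now fix the notation for the general statement. Let $F$ be a finite extension of $\mathbb Q_p$, with residue field of order $q$ and a nontrivial additive character $\psi_F$. Let $\mathbf G$ be a connected reductive group over $F$ with Lie algebra $\fg$. Let $G$ be a topological central extension of $\mathbf G(F)$ by a finite group, possibly trivial.

Let $\gamma$ be a cocharacter of $\mathbf G$ over $F$, let $\fg=\bigoplus_i\fg_i$ be the corresponding grading, and put $\fn=\bigoplus_{i>0}\fg_i$. Take $d\geq1$ such that $\fg_i=0$ for $0<i<d$, and a linear form $\xi$ on $\fg$ which vanishes on $\fg_i$ for $i\neq d$. We assume that $\xi$ is \emph{nondegenerate}:
$$\xi([Y,\fg])\neq0\quad\text{for every nonzero }Y\in\fn.$$
Put $N=\exp\fn\subset G$ and $\psi(\exp Y)=\psi_F(\xi(Y))$. The trivial cocharacter gives $N=1$, which is the case discussed above. Every even nilpotent orbit also gives such data, so Whittaker, Bessel and Shalika periods are included.

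Let $\mathbf H\subset\mathbf G$ be a reductive $F$-subgroup, not necessarily connected, which fixes $\gamma$ and $\xi$. Let $H$ be a closed subgroup of $G$ with image $\mathbf H(F)$. For a unitary admissible representation $(\pi,V)$ of $G$, let $V_\psi$ be the space of $(N,\psi)$-coinvariants, with quotient map $v\mapsto\bar v$. It has the inner product
$$\la\bar v,\bar w\ra_\psi=\int_N\psi(u)^{-1}\la\pi(u)v,w\ra\,du .$$
Here the integral means the eventual value of the integrals over an exhausting sequence of compact open subgroups (Proposition \ref{inner}). We let $h\in H$ act on $V_\psi$ by $|\det(\Ad(h)|_{\fn})|^{-1/2}\pi(h)$. This action is unitary.

\begin{thm}\label{main}
Let $\pi$ and $\sigma$ be unitary admissible representations of $G$ and $H$. Suppose that all matrix coefficients $\la hv,w\ra$ of $E=V_\psi\otimes\sigma$ are integrable over $H$. Then
$$\cP(v,v)=\int_H\la hv,v\ra\,dh\ \geq\ 0\qquad\text{for all }v\in E,$$
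and $\cP$ induces a positive definite form on the coinvariants $E_H$.
\end{thm}

The second part of the proof is a statement about $H$ alone. Let $\cL$ be the convolution algebra of integrable functions on $H$ which are bi-invariant under some compact open subgroup, with the involution $f^*(h)=\overline{f(h^{-1})}$.

\begin{thm}\label{main2}
Let $H$ be the group of $F$-points of a connected reductive group. Let $a=a^*\in M_n(\cL)$, and suppose that $a=aba$ for some $b\in M_n(\cL)$. If $\sigma(a)\geq0$ for every irreducible tempered representation $\sigma$, then $\sigma(a)\geq0$ for every irreducible unitary representation $\sigma$.
\end{thm}

Section 2 constructs the inner product on $V_\psi$. Section 3 establishes the resolution of the identity, Proposition \ref{resolution}. Section 4, which is independent of the previous two, proves Theorem \ref{main2}. In Section 5 we deduce Theorem \ref{main} and give the applications and the example.

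\textbf{Remark}. Several of the tools have close antecedents. The compact open subgroups of Section 2 follow Rodier \cite{Rod}, M\oe glin and Waldspurger \cite{MW}, and Varma \cite{Var}. In the Whittaker case the integral over $N$ is the stable integral of Lapid and Mao \cite{LM}. When $H=G$, identities like that of Section 3 are due to Meyer and Solleveld \cite{MeS} and to Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV}, after Schneider and Stuhler \cite{SS}.

The deformation in Section 4 is Vogan's \cite{Vog}, carried over to $p$-adic groups by Barbasch and Moy \cite{BM}. Dan Ciubotaru \cite{Ciu} combined it with the rigid trace Paley--Wiener theorem to study unitarity for types, and we use the same combination. Those works follow signatures on representations of compact subgroups, whereas we follow the signature of a matrix of integrable functions. We make no claim about archimedean fields or about periods attached to nilpotent orbits that admit no grading of the above kind.

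\section{Lattices and the inner product on $V_\psi$}

\subsection{}
There is a conjugation equivariant map $X\mapsto e^X$ from an invariant neighbourhood of $0$ in $\fg$ to $G$, which satisfies the Campbell--Hausdorff formula near $0$. For $\mathbf G(F)$ it is the usual exponential. For an extension of degree $k$, take the $k$-th power of any lift of $e^{X/k}$; the formula holds because the extension splits over an open subgroup.

Put $\omega(X,Y)=\xi([X,Y])$ and $\fq=\bigoplus_{i\leq0}\fg_i$. The subalgebras $\fn$ and $\fq$ are isotropic for $\omega$. Let $\fc=\{X\in\fq\mid\omega(\fn,X)=0\}$, and choose a graded $\mathbf H$-stable complement $\fm$ to $\fc$ in $\fq$. By nondegeneracy, $\omega$ pairs $\fn$ and $\fm$ perfectly.

All lattices are modules over the ring of integers of $F$. We call a lattice $\fb\subset\fq$ \emph{split} if it is graded and $\fb=(\fb\cap\fc)\oplus(\fb\cap\fm)$. Then
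$$\fb^\perp=\{Y\in\fn\mid\psi_F(\omega(Y,\fb))=1\}$$
is a graded lattice in $\fn$. For two split lattices, duality between $\fn$ and $\fm$ gives
\begin{equation}\label{dual}
(\fb\cap\fb')^\perp=\fb^\perp+\fb'^\perp .
\end{equation}

Let $\theta=p^d\Ad(\gamma(p))^{-2}$. It acts on $\fg_i$ by $p^{d-2i}$, so it expands $\fn$, contracts $\fq$ and preserves the set of split lattices. Moreover
\begin{equation}\label{scale}
[\theta X,\theta Y]=p^d\theta[X,Y],\qquad \xi(\theta X)=p^{-d}\xi(X),\qquad \omega(\theta X,\theta Y)=\omega(X,Y).
\end{equation}
For a split lattice $\fb$ and an integer $t$, put $\Lambda^t=\theta^t(\fb^\perp\oplus\fb)$. For large $t$ define
$$K^t_\fb=\exp\Lambda^t,\qquad N^t_\fb=\exp(\theta^t\fb^\perp),\qquad Q^t_\fb=\exp(\theta^t\fb).$$
As $t$ grows, $N^t_\fb$ increases to $N$ and $Q^t_\fb$ decreases to $\{1\}$.

\begin{lemma}\label{groups}
There is an integer $t_0(\fb)$, depending only on the $H$-orbit of $\fb$, such that the following hold for $t\geq t_0(\fb)$.
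\begin{enumerate}
\item For $Z,Z'\in\Lambda^t+\Lambda^{t+1}$ we have $\log(e^Ze^{Z'})\in Z+Z'+p\Lambda^t$. The three sets above are compact groups, $K^t_\fb$ is open, and $K^t_\fb=N^t_\fb Q^t_\fb$.
\item There is a character $\chi$ of $K^t_\fb$ which is $\psi$ on $N^t_\fb$ and trivial on $Q^t_\fb$.
\item If $X\in\theta^t\fb$ and $Y\in\theta^{t+1}\fb^\perp$, then $e^{-Y}e^Xe^Y\in K^t_\fb$ and $\chi(e^{-Y}e^Xe^Y)=\psi_F(\omega(X,Y))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $O(p^k)$ for an element of $p^{k-c}\Lambda^t$, with $c$ independent of $t$. The lattice $\Lambda^t+\Lambda^{t+1}$ is conjugate to $p^{dt}(\Lambda^0+\Lambda^1)$, so the Campbell--Hausdorff formula applies to it for large $t$. By \eqref{scale},
$$\log(e^Ze^{Z'})=Z+Z'+\tfrac12[Z,Z']+O(p^{2dt}),\qquad [Z,Z']=O(p^{dt}).$$
The self-map $Y+X\mapsto\log(e^Ye^X)$ of $\Lambda^t$, where $Y\in\fn$ and $X\in\fq$, differs from the identity by a contraction. It is therefore bijective, and (1) follows.

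By \eqref{scale}, for large $t$ the function $\psi_F\circ\xi$ is trivial on the terms $O(p^{2dt})$, and $\psi_F\circ\frac12\omega$ is trivial on the pairs $(O(1),O(p^{dt}))$. For $Z=Y+X\in\Lambda^t$, decomposed as before, define
$$\chi(e^Z)=\psi_F\big(\xi(Z)-\tfrac12\omega(Y,X)\big).$$
Since $\omega(Z,Z')=\omega(Y,X')-\omega(Y',X)$, we obtain
$$\chi(e^Ze^{Z'})=\chi(e^Z)\chi(e^{Z'})\psi_F(-\omega(Y',X))=\chi(e^Z)\chi(e^{Z'}).$$
This proves (2). Part (3) follows from $\Ad(e^{-Y})X=X+[X,Y]+O(p^{2dt})$. All the assertions are preserved by conjugation by $H$.
\end{proof}

\subsection{}
Let $(\pi,V)$ be a unitary admissible representation of $G$. For a character $\eta$ of a compact subgroup $U$, write $\epsilon(U,\eta)$ for the orthogonal projection onto the $\eta$-eigenspace of $U$, and put $\epsilon(U)=\epsilon(U,1)$. Let $V^t_\fb$ be the $\chi$-eigenspace of $K^t_\fb$. It is finite dimensional, and by Lemma \ref{groups}
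\begin{equation}\label{factor}
\epsilon(K^t_\fb,\chi)=\epsilon(N^t_\fb,\psi)\,\epsilon(Q^t_\fb).
\end{equation}
In particular, $V^t_\fb$ has the same image in $V_\psi$ as the space of $Q^t_\fb$-fixed vectors. These images increase with $t$ and exhaust $V_\psi$.

\begin{lemma}\label{stable}
Let $\fb,\fb'$ be split lattices and $r\geq t_0(\fb),t_0(\fb')$. Suppose that $Q^r_\fb$ fixes $v$ and $Q^r_{\fb'}$ fixes $w$. Then
$$I(s,t)=\int_{N^s_{\fb'}N^t_\fb}\psi(u)^{-1}\la\pi(u)v,w\ra\,du$$
is independent of $s,t\geq r$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove $I(s,t+1)=I(s,t)$. Both domains are invariant under $N^s_{\fb'}$ on the left and $N^t_\fb$ on the right. We may therefore replace $v$ by $\epsilon(N^t_\fb,\psi)v$ and $w$ by $\epsilon(N^s_{\fb'},\psi)w$. By \eqref{factor} we then have $v\in V^t_\fb$ and $w\in V^s_{\fb'}$.

Suppose that the integrand is nonzero at $u=u'e^Y$, where $u'\in N^s_{\fb'}$ and $Y\in\theta^{t+1}\fb^\perp$. Then $\la\pi(e^Y)v,w\ra\neq0$. For $X\in\theta^t\fb\cap\theta^s\fb'$, the element $e^X$ fixes $w$ and multiplies $\pi(e^Y)v$ by $\psi_F(\omega(X,Y))$, so this scalar is $1$. By \eqref{dual}, $Y=Y'+Y''$ with $Y'\in\theta^s\fb'^\perp$ and $Y''\in\theta^t\fb^\perp$. Since $Y'$ also lies in $\theta^{t+1}\fb^\perp$, Lemma \ref{groups}(1) gives $e^{-Y'}e^Y\in N^t_\fb$. Hence $u\in N^s_{\fb'}N^t_\fb$.
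\end{proof}

\begin{prop}\label{inner}
For $v,w\in V$, the integral of $\psi(u)^{-1}\la\pi(u)v,w\ra$ over $N^t_\fb$ is constant for large $t$, and its value does not depend on $\fb$. It defines an inner product $\la\ ,\ \ra_\psi$ on $V_\psi$, for which the normalized action of $H$ is unitary. If $r\geq t_0(\fb),t_0(\fb')$, $v\in V^r_\fb$ and $w\in V^r_{\fb'}$, then
\begin{equation}\label{twopoint}
\la\bar v,\bar w\ra_\psi=\vol(N^r_{\fb'}N^r_\fb)\,\la v,w\ra .
\end{equation}
\end{prop}

\begin{proof}
The set $N^s_{\fb'}N^t_\fb$ equals $N^t_\fb$ when $t\gg s$ and $N^s_{\fb'}$ when $s\gg t$. So the first assertion follows from Lemma \ref{stable}. The form descends to $V_\psi$ because the $N^t_\fb$ exhaust $N$. Formula \eqref{twopoint} is the value of $I(r,r)$, whose integrand is constant. Taking $\fb=\fb'$ shows that the form is positive definite. Finally, $h\in H$ permutes the split lattices, fixes $\psi$, and multiplies $du$ by $|\det(\Ad(h)|_\fn)|$.
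\end{proof}

\section{A resolution of the identity on the building of $H$}

In this section $\mathbf H$ is connected and $H\to\mathbf H(F)$ is bijective.

\subsection{}\label{cells}
Let $\cB$ be the enlarged Bruhat--Tits building of $H$. The action of $H$ on $\cB$ is proper and cocompact. By \cite[Theorem 2.2.1]{Lan}, an inclusion of connected reductive groups induces an equivariant map of enlarged buildings which carries each apartment affinely into an apartment. Apply this to $\mathbf H\to\mathbf H\times\prod_kGL(\fq_k)$, where the $\fq_k$ are the homogeneous components of $\fc$ and of $\fm$.

The enlarged building of $GL(\fq_k)$ is the space of norms on $\fq_k$. Taking the maximum over $k$, we obtain an $H$-equivariant family of norms $\|\cdot\|_x$ on $\fq$, indexed by $x\in\cB$. On each apartment $A$ they have the form
$$\Big\|\sum_jc_jX_j\Big\|_x=\max_j|c_j|\,q^{-\lambda_j(x)},$$
for a basis $(X_j)$ of $\fq$ and affine functions $\lambda_j$ on $A$. By equivariance, the gradients of the $\lambda_j$ are rational.

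Let $\fb_x=\{X\mid\|X\|_x<1\}$. This is a split lattice. If $y'$ lies on the segment $[y,x]$ and is close enough to $y$, then
\begin{equation}\label{convex}
p\,\fb_{y'}\subset\fb_y\subset\fb_{y'}\subset\fb_y+\fb_x .
\end{equation}
To see this, work one coordinate at a time in an apartment containing $x$ and $y$. The first two inclusions hold because $\lambda_j$ is continuous and the inequality defining $\fb_y$ is strict. If the $j$-th coordinate ideal grows from $y$ to $y'$, then $\lambda_j$ increases along the segment, so the ideal at $x$ contains the ideal at $y'$.

We subdivide $\cB$ so that $\fb_x$ is constant on each piece. Fix an apartment $A$, with stabilizer $H_A$. Take the walls of $A$, the hyperplanes $\{\lambda_j\in\mathbb Z\}$, the hyperplanes of a rational coordinate grid, and all their translates under $H_A$. These hyperplanes have rational directions and form finitely many orbits under the translations in $H_A$, so the arrangement is locally finite. Its facets are bounded, relatively open, convex polytopes.

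We call these facets and their $H$-translates \emph{cells}. For $h\in H$, the set $A\cap h^{-1}A$ is a union of Bruhat--Tits facets, on which $h$ agrees with an element of $H_A$ \cite[\S7.4]{BT}. Hence the cells partition $\cB$. They form finitely many $H$-orbits, their stabilizers are compact and open, and any two of them lie in a common apartment.

Fix $x\in\cB$. For a cell $C$, let $C^x$ be the cell that contains $y+\varepsilon(x-y)$ for $y\in C$ and small $\varepsilon>0$. It does not depend on $y$: it has the position of $C$ relative to each hyperplane not containing $C$, and the position of $x$ relative to the others.

\begin{lemma}\label{gram}
For every cell $C'$, the sum $\sum_{C^x=C'}(-1)^{\dim C}$ is $1$ if $x\in C'$ and $0$ otherwise.
\end{lemma}

\begin{proof}
Work in an apartment containing $C'$ and $x$. Every $C$ in the sum is a face of the polytope $\overline{C'}$, and the sum is empty unless $x$ lies in the affine span of $C'$. In that span, $C^x=C'$ exactly when $x$ is in the interior of the tangent cone $T_C$ of $\overline{C'}$ along $C$.

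The Brianchon--Gram identity for the closed cones states that
$$\sum_C(-1)^{\dim C}1_{T_C}=1_{\overline{C'}},$$
the sum being over all nonempty faces. Evaluate it at $x+\varepsilon(x-z)$, with $z\in C'$ and $\varepsilon>0$ small. This point lies in $T_C$, or in $\overline{C'}$, exactly when $x$ lies in the interior of that set.
\end{proof}

\subsection{}
The lattices $\fb_x$ form finitely many $H$-orbits, so we may fix $r$ with $r\geq t_0(\fb_x)$ for all $x$. Write $K_x,N_x,Q_x,V_x$ for the objects of Section 2 attached to $\fb_x$ and $r$. Put $E=V_\psi$, and let $E_x$ be the image of $V_x$ in $E$. It is finite dimensional, so there is an orthogonal projection $e_x$ of $E$ onto $E_x$. We have $e_{hx}=he_xh^{-1}$. For $x$ in a cell $C$ we also write $E_C$ and $e_C$.

\begin{lemma}\label{markov}
For every cell $C$ and every $x\in\cB$, we have $e_Ce_x=e_{C^x}e_x$.
\end{lemma}

\begin{proof}
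Take $y\in C$ and $y'\in C^x\cap[y,x]$ satisfying \eqref{convex}. Then $Q_y\subset Q_{y'}$, so $E_{y'}\subset E_y$. Every $X\in\theta^r\fb_{y'}$ is a sum $X_1+X_2$ with $X_1\in\theta^r\fb_y$ and $X_2\in\theta^r(\fb_{y'}\cap\fb_x)$. By Lemma \ref{groups}(1),
$$\log(e^Xe^{-X_2})\in X_1+p\,\theta^r\fb_{y'}\subset\theta^r\fb_y .$$
Thus $Q_{y'}=Q_y(Q_{y'}\cap Q_x)$, and so $\epsilon(Q_y)v=\epsilon(Q_{y'})v$ for $v\in V_x$.

Let $v\in V_x$ and $v'=\epsilon(K_y,\chi)v$. For $w\in V_y$, two applications of \eqref{twopoint} give
$$\la\bar v,\bar w\ra_\psi=\vol(N_yN_x)\la v',w\ra=\frac{\vol(N_yN_x)}{\vol(N_y)}\la\overline{v'},\bar w\ra_\psi .$$
Hence $e_y\bar v$ is a multiple of $\overline{v'}$. By \eqref{factor}, $\overline{v'}$ is the image of $\epsilon(Q_y)v=\epsilon(Q_{y'})v$, so it lies in $E_{y'}$. Since $E_{y'}\subset E_y$, we conclude that $e_y\bar v=e_{y'}e_y\bar v=e_{y'}\bar v$.
\end{proof}

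From now on we drop the subscript $\psi$ from the inner product. Choose representatives for the $H$-orbits of cells, and an orthonormal basis of $E_C$ for each representative $C$. List all these basis vectors as $u_1,\dots,u_n$. If $u_i$ was chosen for $C$, put $c_i=(-1)^{\dim C}/\vol(H_C)$, where $H_C$ is the stabilizer of $C$.

\begin{prop}\label{resolution}
Suppose that the matrix coefficients of $E$ are integrable over $H$. Let $\lambda$ be a linear form on $E$ which is bounded on every $H$-orbit. Then for $x\in\cB$ and $v\in E_x$,
\begin{equation}\label{frame}
\lambda(v)=\sum_{i=1}^nc_i\int_H\la v,hu_i\ra\,\lambda(hu_i)\,dh .
\end{equation}
\end{prop}

\begin{proof}
For a representative $C$ we have $e_{hC}v=\sum\la v,hu_i\ra hu_i$, the sum being over the basis chosen for $C$. So the right side of \eqref{frame} is the absolutely convergent series
$$\sum_C(-1)^{\dim C}\lambda(e_Cv)$$
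over all cells of $\cB$. By Lemma \ref{markov} we may replace $e_C$ by $e_{C^x}$. Group the terms according to $C^x$. By Lemma \ref{gram}, what remains is $\lambda(e_xv)=\lambda(v)$.
\end{proof}

\begin{cor}\label{regular}
Under the same hypothesis, define $a\in M_n(\cL)$ by $a_{ij}(h)=\la u_i,hu_j\ra$. Then $a=a^*$, and $a=aba$ for some $b\in M_n(\cL)$. Moreover $\tau(a)\geq0$ for every irreducible tempered representation $\tau$ of $H$.
\end{cor}

\begin{proof}
Clearly $a_{ji}^*=a_{ij}$. Formula \eqref{frame} with $v=u_i$ and $\lambda=\la\,\cdot\,,gu_j\ra$ reads
$$a_{ij}(g)=\sum_kc_k\,(a_{ik}*a_{kj})(g).$$
So we may take $b=\mathrm{diag}(c_ke_K)$, where $e_K$ is the normalized characteristic function of a compact open subgroup $K\subset H$ fixing all the $u_k$. For $f_1,\dots,f_n\in C_c^\infty(H)$,
$$\sum_{i,j}\la a_{ij}*f_j,f_i\ra_{L^2(H)}=\Big\|\sum_i\int_H\overline{f_i(h)}\,h^{-1}u_i\,dh\Big\|^2\geq0 .$$
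Thus $a$ is positive in the regular representation, which weakly contains every tempered representation \cite{CHH}.
\end{proof}

\section{Signatures and the unitary dual of $H$}

In this section $H$ is the group of $F$-points of a connected reductive group, and representations are smooth of finite length.

\subsection{}
For a compact open subgroup $K$, let $\cL_K\subset\cL$ be the Banach algebra of bi-$K$-invariant functions. Let $\cH_K$ be its dense subalgebra of compactly supported functions. We only use subgroups $K$ for which $X\mapsto X^K$ is an equivalence from a finite union of Bernstein blocks to the category of $\cH_K$-modules, and kills the other blocks. There are arbitrarily small such $K$ \cite[3.9]{BD}.

Fix a minimal parabolic subgroup with Levi factor $M_0$, Weyl group $W$ and half sum of positive roots $\rho$. For a Levi subgroup $M\supset M_0$, put $\fa_M^*=X^*(M)\otimes\mathbb R\subset\fa_{M_0}^*$, and give $\fa_{M_0}^*$ a $W$-invariant inner product. Each $\nu\in\fa_M^*$ defines a positive unramified character $\chi_\nu$ of $M$. If $P$ has Levi factor $M$ and $\tau$ is an irreducible tempered representation of $M$, we write $I(P,\tau,\nu)$ for the normalized induction of $\tau\otimes\chi_\nu$. When $\nu$ is strictly positive for $P$, the triple is a \emph{Langlands datum} and $I(P,\tau,\nu)$ is a \emph{standard module}.

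We use the Langlands classification in the following form (\cite[XI.2]{BW}, \cite[VII.4]{Ren}). A standard module has a unique irreducible quotient $J(P,\tau,\nu)$. This quotient occurs with multiplicity one, and it is the image of the standard intertwining operator into $I(\bar P,\tau,\nu)$. Every irreducible representation arises in this way from a datum which is unique up to conjugacy. Any other constituent $J(P',\tau',\nu')$ of $I(P,\tau,\nu)$ has $\|\nu'\|<\|\nu\|$.

Let $z(J)\in\fa_{M_0}^*/W$ be the real part of the central character of the cuspidal support of $J=J(P,\tau,\nu)$, and define $z(\tau)$ in the same way. Since $z(\tau)$ is orthogonal to $\fa_M^*$, we may put
$$\ell(J)=\|z(\tau)\|^2=\|z(J)\|^2-\|\nu\|^2 .$$
All constituents of $I(P,\tau,\nu)$ have the same cuspidal support, so those other than $J$ have a strictly larger value of $\ell$.

Now $\tau$ is a summand of a representation induced from a discrete series, and a Bernstein block of a Levi subgroup contains finitely many discrete series up to unramified twist \cite[VIII.1.2]{Wal}. Hence $\ell$ takes finitely many values on each block, and we may argue by \emph{downward induction on $\ell$}. In particular, the standard modules form a basis of the Grothendieck group $R(H)$.

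Call a representation \emph{bounded} if its matrix coefficients are bounded. Subquotients of bounded representations are bounded, and $\cL$ acts on every bounded representation. The next lemma is standard (compare \cite[XI.3]{BW}).

\begin{lemma}\label{bounded}
If $J(P,\tau,\nu)$ is bounded, then so is $I(P,\tau,t\nu)$ for $0\leq t\leq1$.
\end{lemma}

\begin{proof}
Let $\rho_P$ be the projection of $\rho$ to $\fa_M^*$, taking $P$ standard. Since $J$ embeds in $I(\bar P,\tau,\nu)$, its unnormalized Jacquet module along $\bar P$ has the quotient $\tau\otimes\chi_{\nu-\rho_P}$. Casselman's theorem on the asymptotics of matrix coefficients \cite[\S4]{Cas} then gives $\la\nu-\rho_P,Z\ra\leq0$ for all dominant $Z\in\fa_M$. For dominant $Z\in\fa_{M_0}$, the projection of $Z$ to $\fa_M$ is dominant, so
$$\la\nu,Z\ra\leq\la\rho_P,Z\ra\leq\la\rho,Z\ra .$$
Thus $\nu$, and with it $t\nu$, lies in the convex hull of $W\rho$.

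For real $\mu$, let $\varphi_\mu$ be the spherical function of the unramified principal series with exponent $\mu$. The coefficients of $\tau$ are dominated by the Harish-Chandra function $\Xi^M$ \cite{CHH}. Write a coefficient of $I(P,\tau,t\nu)$ as an integral over a special maximal compact subgroup and insert this bound. By transitivity of induction, the coefficient is $O(\varphi_{t\nu})$. The function $\mu\mapsto\varphi_\mu(h)$ is convex, $W$-invariant and equal to $1$ at $\rho$. Hence $\varphi_{t\nu}\leq1$.
\end{proof}

\subsection{}
Call $a\in M_n(\cL)$ \emph{regular} if $a=a^*$ and $a=aba$ for some $b\in M_n(\cL)$. Let $X$ be a bounded representation with an invariant Hermitian form $\beta$, possibly degenerate, and extend $\beta$ to $X^n$ as an orthogonal sum. The Hermitian form $(v,w)\mapsto\beta(av,w)$ on $X^n$ has finite rank. Let
$$s_a(X,\beta)\in\mathbb Z$$
be its signature, that is, the number of positive squares minus the number of negative squares. It is unchanged on dividing $X$ by the radical of $\beta$. If $a\in M_n(\cL_K)$, it can be computed on $(X^K)^n$.

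\begin{lemma}\label{invertible}
If $a\in M_n(\cL_K)$ is regular, there is a self-adjoint $a'\in M_{2n}(\cH_K)$, invertible in $M_{2n}(\cL_K)$, such that $s_{a'}=2s_a$.
\end{lemma}

\begin{proof}
We may assume $b\in M_n(\cL_K)$. Replacing $b$ by $b^*ab$, we may also assume $b=b^*=bab$. Then
$$\tilde a=\begin{pmatrix}a&1-ab\\1-ba&b\end{pmatrix}
\quad\text{is self-adjoint with inverse}\quad
\begin{pmatrix}b&1-ba\\1-ab&a\end{pmatrix}.$$
Let $\beta$ be nondegenerate and $Y=(X^K)^n$. For the form defined by $\tilde a$, the space $Y\oplus Y$ is the orthogonal sum of
$$baY\oplus0,\qquad 0\oplus abY,\qquad (1-ba)Y\oplus(1-ab)Y .$$
The first has signature $s_a$, and $(v,0)\mapsto(0,av)$ is an isometry from it onto the second. The third is nondegenerate and is a sum of two isotropic subspaces, so it has signature $0$. Thus $s_{\tilde a}=2s_a$.

Choose a self-adjoint $a'\in M_{2n}(\cH_K)$ so close to $\tilde a$ that the segment between them consists of invertible elements. The forms along this segment are nondegenerate, so their signature is constant.
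\end{proof}

\begin{lemma}\label{witt}
Let $D$ be a finite linear combination of functions $s_a$ with $a$ regular, and let $X$ be bounded. If $D$ vanishes on every invariant Hermitian form on every irreducible subquotient of $X$, then $D(X,\beta)=0$ for all $\beta$.
\end{lemma}

\begin{proof}
By Lemma \ref{invertible} we may assume that each $a$ is invertible over $\cL_K$, for a common $K$. We use induction on the length of $X$, and may assume that $\beta$ is nondegenerate. An irreducible subrepresentation $S$ is either nondegenerate or isotropic. In the first case $X=S\oplus S^\perp$, and $D$ is additive. In the second case $a$ acts bijectively on $(S^K)^n$. So $(S^K)^n$ is isotropic for $\beta(a\,\cdot,\cdot)$, with orthogonal complement $((S^\perp)^K)^n$. Hence $s_a(X,\beta)=s_a(S^\perp/S,\beta)$.
\end{proof}

We next recall the Jantzen filtration \cite[\S3]{Vog}. Let $Y$ be a finite dimensional space with actions $\sigma_t$ of $\cH_K$ and invariant Hermitian forms $\beta_t$, analytic in a real variable $t$ near $t_0$. Let $Y^j$ be the set of values $v(t_0)$ of analytic functions $v(t)$ such that $\beta_t(v(t),\cdot)=O((t-t_0)^j)$. It is stable under $\sigma_{t_0}$. It carries the invariant form
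$$\beta^j(v(t_0),w(t_0))=\lim_{t\to t_0}(t-t_0)^{-j}\beta_t(v(t),w(t)),$$
whose radical is $Y^{j+1}$.

\begin{lemma}\label{jantzen}
Let $a=a^*\in M_n(\cH_K)$, and suppose that $\sigma_{t_0}(a)$ is invertible. For $t\neq t_0$ close to $t_0$,
$$s_a(Y,\beta_t)=\sum_{j\geq0}\sgn(t-t_0)^j\,s_a(Y^j,\beta^j),$$
where $a$ acts through $\sigma_t$ on the left and through $\sigma_{t_0}$ on the right.
\end{lemma}

\begin{proof}
In a suitable analytic basis, an analytic family of Hermitian forms is diagonal with entries $\pm(t-t_0)^j$ or $0$. So its signature is the sum of the signatures of its limit forms, with the signs displayed. Apply this to $\beta_t(\,\cdot\,,\sigma_t(a)\,\cdot\,)$ on $Y^n$. As $\sigma_t(a)$ is invertible near $t_0$, this family has the filtration $(Y^j)^n$ and the limit forms $\beta^j(\,\cdot\,,\sigma_{t_0}(a)\,\cdot\,)$.
\end{proof}

\begin{prop}\label{rigid}
Let $D$ be a finite linear combination of functions $s_a$ with $a$ regular. Suppose that $D$ vanishes on the inner product of every irreducible tempered representation. Then $D(X,\beta)=0$ for every bounded $X$ and every $\beta$.
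\end{prop}

\begin{proof}
By Lemma \ref{invertible} we may assume that each $a$ has entries in $\cH_K$ and is invertible over $\cL_K$. By Lemma \ref{witt} it suffices to treat a bounded irreducible $J=J(P,\tau,\nu)$ with $J^K\neq0$ and a nonzero invariant Hermitian form. Such a form is unique up to a real scalar, so $|D(J)|$ is well defined. We use downward induction on $\ell(J)$, and may assume $\nu\neq0$.

Put $I_t=I(P,\tau,t\nu)$, and let $J_t$ be its Langlands quotient for $t>0$. By Lemma \ref{bounded}, $I_t$ is bounded for $0\leq t\leq1$. The spaces $I_t^K$ are identified with a fixed space $Y$, on which $\cH_K$ acts analytically in $t$.

The Hermitian dual of $J_t$ is $J(\bar P,\tau,-t\nu)$. Since $J_1$ is Hermitian, some $w\in H$ conjugates $(P,\tau,\nu)$ to $(\bar P,\tau,-\nu)$. The same $w$ shows that every $J_t$ is Hermitian. It also identifies $I(\bar P,\tau,t\nu)$ with $I(P,\tau,-t\nu)$, the Hermitian dual of $I_t$.

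The standard intertwining operator is meromorphic in $t$, and it is regular and nonzero for $t>0$ \cite[IV.1.1, IV.2.1]{Wal}. It therefore defines a nonzero meromorphic family of invariant sesquilinear forms on the $I_t$. Taking the Hermitian part of this family or of $\sqrt{-1}$ times it, we obtain a nonzero meromorphic family $\beta_t$ of invariant Hermitian forms.

For $t>0$, the quotient of $I_t$ by the radical of any nonzero invariant Hermitian form is $J_t$. Indeed, this quotient has $J_t$ as its unique irreducible quotient. By duality it also has $J_t$ as a subrepresentation, and $J_t$ occurs only once.

Fix $t_0\in[0,1]$, and multiply $\beta_t$ by a power of $t-t_0$ so that it is analytic and nonzero at $t_0$. Lemma \ref{jantzen} applies, because $I_{t_0}$ is bounded.

Suppose first that $t_0>0$. Then $Y^0/Y^1=J_{t_0}^K$. The constituents of $Y^1$ come from bounded representations on which $\ell$ exceeds $\ell(J_{t_0})=\ell(J)$. By induction and Lemma \ref{witt}, $D(Y^j,\beta^j)=0$ for $j\geq1$. So $|D(J_t)|$ is locally constant, hence constant, on $(0,1]$.

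If $t_0=0$, all constituents of $I_0$ are tempered, so $D(Y^j,\beta^j)=0$ for all $j$. Thus $D(J_t)=0$ for small $t>0$, and therefore for $t=1$.
\end{proof}

\subsection{}
It remains to compare ranks. We need the rigid trace Paley--Wiener theorem of Ciubotaru and He \cite{CH}, in the form given in \cite[Theorem 3.5]{Ciu}; see also Dat \cite{Dat}. Write $i_M$ for normalized induction $R(M)\to R(H)$.

\begin{thm}[\cite{CH}]\label{pw}
Let $\Phi:R(H)\to\mathbb C$ be additive and supported on finitely many Bernstein blocks. Suppose that for every Levi subgroup $M$ and every $\varrho\in R(M)$, the number $\Phi(i_M(\varrho\otimes\chi))$ is independent of the unramified character $\chi$ of $M$. Then $\Phi$ is a finite linear combination of functions $X\mapsto\dim\mathrm{Hom}_U(\kappa,X)$, with $U$ a compact open subgroup and $\kappa$ an irreducible representation of $U$.
\end{thm}

\begin{lemma}\label{rank}
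Let $a\in M_n(\cL)$ be regular, and let $\rk_a(X)$ be the rank of $a$ on $X^n$. There are self-adjoint idempotents $f_1,\dots,f_k\in C_c^\infty(H)$ and scalars $m_i$ such that $\rk_a(X)=\sum_im_i\rk_{f_i}(X)$ for all bounded $X$.
\end{lemma}

\begin{proof}
The idempotent $ba$ has the same kernel as $a$, so $\rk_a(X)=\tr(ba\,|\,X^n)$. Thus $\rk_a$ is additive in exact sequences. For $f\in\cL_K$, the eigenvalues of $f$ on $X^K$ lie in its spectrum in $\cL_K$, so
$$|\tr(f\,|\,X)|\leq\|f\|_1\dim X^K .$$
Approximating $ba$ by compactly supported matrices, we see that $\rk_a$ is continuous, hence constant, on any connected continuous family of bounded induced representations.

Define $\Phi$ on the basis of standard modules by
$$\Phi(I(P,\tau,\nu))=\rk_a(I(P,\tau,0)).$$
It is supported on finitely many blocks. If $J(P,\tau,\nu)$ is bounded, then $\Phi$ and $\rk_a$ agree on $I(P,\tau,\nu)$, by Lemma \ref{bounded} and continuity. By downward induction on $\ell$ they agree on all bounded representations.

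We check the remaining hypothesis of Theorem \ref{pw}. By the Langlands classification for $M$ and transitivity of induction, we may assume that $\varrho$ is irreducible and tempered. Write $\chi=\chi'\chi_\nu$ with $\chi'$ unitary, and induce first to the Levi subgroup whose roots are orthogonal to $\nu$. This expresses $i_M(\varrho\otimes\chi)$ in $R(H)$ as a sum of standard modules with exponent $\nu$, and gives
$$\Phi(i_M(\varrho\otimes\chi))=\rk_a(i_M(\varrho\otimes\chi')).$$
The right side is constant, since the unitary unramified characters form a connected group.

Theorem \ref{pw} now applies. Each function $\dim\mathrm{Hom}_U(\kappa,\cdot)$ is a multiple of $\rk_f$, where $f$ is the idempotent attached to $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
With the notation of Lemma \ref{rank}, put $D=s_a-\sum_im_is_{f_i}$. The $f_i$ are regular. On an irreducible unitary representation $\sigma$ with its inner product we have $s_{f_i}=\rk_{f_i}$, and so
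$$D(\sigma)=s_a(\sigma)-\rk_a(\sigma).$$
This is $-2$ times the number of negative eigenvalues of $\sigma(a)$. By hypothesis it vanishes for tempered $\sigma$. Unitary representations are bounded, so by Proposition \ref{rigid} it vanishes for all $\sigma$.
\end{proof}

\section{The positivity of $\cP$ and the unitarity of theta lifts}

\subsection{}
We can now combine Sections 3 and 4.

\begin{proof}[Proof of Theorem \ref{main}]
We make three reductions. First, let $H_1$ be the preimage in $H$ of $\mathbf H^\circ(F)$, and suppose the theorem known for $H_1$. The finite group $H/H_1$ acts unitarily on $E_{H_1}$. The period for $H$ is a positive multiple of the period for $H_1$ composed with the projection onto the invariants, and these invariants are identified with $E_H$. So we may assume that $\mathbf H$ is connected.

Second, replace $G$ by $G\times H$ and $\pi$ by $\pi\boxtimes\sigma$. Embed $H$ diagonally, and extend $\gamma$ and $\xi$ trivially. This does not change $E$, so we may assume that $\sigma$ is trivial.

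Third, the kernel of $H\to\mathbf H(F)$ is a finite central subgroup of $G$. Both $\cP$ and the map $E\to E_H$ factor through the projection onto its fixed vectors. We replace $V$ by those fixed vectors and divide $G$ and $H$ by the kernel. We are now in the situation of Section 3.

Let $v\in E$. Choose $x\in\cB$, and then $r$ so large that $v\in E_x$. Take the cell of $x$ as one of the representatives, so that $v$ lies in the span of $u_1,\dots,u_n$. By Corollary \ref{regular} and Theorem \ref{main2}, the matrix $a$ is positive in the trivial representation of $H$. That is,
$$\Big(\int_H\la u_i,hu_j\ra\,dh\Big)_{i,j}=\big(\cP(u_i,u_j)\big)_{i,j}$$
is positive semidefinite. Hence $\cP(v,v)\geq0$.

If $\cP(v,v)=0$, then $\cP(v,u_i)=0$ for all $i$ by the Cauchy--Schwarz inequality. For every $H$-invariant linear form $\lambda$, formula \eqref{frame} gives
$$\lambda(v)=\sum_ic_i\,\cP(v,u_i)\,\lambda(u_i)=0 .$$
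So $v$ has image $0$ in $E_H$.
\end{proof}

\subsection{}
Take $N=1$, and let $H'$ be a subgroup of $G$ commuting with $H$. For an irreducible unitary representation $\sigma$ of $H$, the full lift
$$\Theta(\sigma)=(V\otimes\bar\sigma)_H$$
is a representation of $H'$. By Theorem \ref{main} it has an invariant inner product whenever the coefficients of $V\otimes\bar\sigma$ are integrable over $H$.

\begin{cor}\label{li}
Let $(H,H')$ be the preimage in the metaplectic group of an irreducible dual pair of type I over $F$, and let $V$ be the Weil representation. Let $\sigma$ be an irreducible genuine unitary representation of $H$ such that the coefficients of $V\otimes\bar\sigma$ are integrable over $H$. Then Li's form $\cP$ is positive semidefinite, and $\Theta(\sigma)$ is either zero or irreducible and unitary.
\end{cor}

\begin{proof}
The Weil representation is unitary and admissible, so Theorem \ref{main} applies. The representation $\Theta(\sigma)$ has finite length \cite{MVW} and an invariant inner product, so it is semisimple. By Howe duality \cite{GT,GSu}, its maximal semisimple quotient is zero or irreducible.
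\end{proof}

Now let $G$ be split of type $E_8$, let $V$ be its minimal representation, and take the split dual pair $H=G_2(F)$, $H'=F_4(F)$. Magaard and Savin \cite{MaS} studied the lifts of the spherical tempered representations of $H$.

\begin{cor}\label{g2f4}
For every nontrivial irreducible unitary representation $\sigma$ of $G_2(F)$, the period $\cP$ on $V\otimes\bar\sigma$ converges absolutely and defines an $F_4(F)$-invariant inner product on $\Theta(\sigma)$.
\end{cor}

\begin{proof}
Only convergence has to be checked. Number the simple roots $\alpha_i$ and the fundamental weights $\varpi_i$ of $E_8$ as in Bourbaki. The minimal representation is unitary, and it is a subquotient of the unramified principal series with exponent $\nu=\rho-\varpi_4$ \cite{KS,GS}. For a dominant cocharacter $\lambda$, let $t_\lambda$ be its value at a uniformizer. The coefficients of $V$ are $O(\varphi_\nu)$, and for every $\varepsilon>0$
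$$\varphi_\nu(t_\lambda)\leq q^{\la\nu,\lambda\ra}\,\Xi(t_\lambda)\ll_\varepsilon q^{-\la\varpi_4,\lambda\ra+\varepsilon\|\lambda\|}.$$

A maximal torus of $G_2$ is the centre of the standard Levi subgroup of type $E_6$. The restrictions of $\alpha_7$ and $\alpha_8$ are the short and long simple roots of $G_2$. The dominant cocharacters of $G_2$ are therefore $\lambda=m\varpi_7^\vee+n\varpi_8^\vee$ with $m,n\geq0$, and
$$\la\varpi_4,\lambda\ra=12m+6n,\qquad \la2\rho_{G_2},\lambda\ra=10m+6n .$$
The Cartan double coset of $t_\lambda$ in $H$ has volume $O(q^{10m+6n})$. Since $\sigma$ is nontrivial, its coefficients on this coset are $O(q^{-\delta(m+n)})$ for some $\delta>0$ \cite{Oh}. For small $\varepsilon$, the product of the three bounds is summable over $m$ and $n$.
\end{proof}

\subsection{}\label{example}
We finish by showing that the integrability of the single coefficient $\la hv,v\ra$ would not be enough in Theorem \ref{main}.

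Let $F'/F$ be the unramified quadratic extension, $G=PGL_2(F')$ and $H=PGL_2(F)$. The tree of $H$ lies isometrically in the tree of $G$. Fix $1<u<q$ and put $z_\pm=u^{\pm1}/q$. The corresponding spherical complementary series $\pi$ of $G$ has a spherical unit vector $v_0$, whose coefficient at distance $k$ from the origin is
$$\varphi(k)=c_+z_+^k+c_-z_-^k .$$
The eigenvalue equation at the origin and the condition $\varphi(0)=1$ give
$$c_+(z_+^{-1}-z_+)=-c_-(z_-^{-1}-z_-)=\kappa$$
for some $\kappa>0$.

Give the maximal compact subgroup $PGL_2(\mathfrak o_F)$ volume $1$. Let $\delta_0$ be the unit of the spherical Hecke algebra of $H$, and let $T$ be the adjacency operator of its tree. For $z\neq0$, the operator $qz+z^{-1}-T$ takes the radial function $z^k$ to $(z^{-1}-z)\delta_0$. Put $\mu_\pm=qz_\pm+z_\pm^{-1}$, so that $\mu_+<q+1<\mu_-$, and let $R=(\mu_+-T)(\mu_--T)$. Then
$$R*\varphi|_H=\kappa(\mu_--\mu_+)\,\delta_0 .$$

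The coefficient of $v=\pi(R)v_0$ on $H$ is therefore $\kappa(\mu_--\mu_+)R$. It has compact support, and
$$\int_H\la\pi(h)v,v\ra\,dh=\kappa(\mu_--\mu_+)(\mu_+-q-1)(\mu_--q-1)<0 .$$
Theorem \ref{main} does not apply here, because $qz_+>1$ and so $\varphi$ is not integrable over $H$.

\begin{thebibliography}{MVW}
\bibitem[BM]{BM} D. Barbasch and A. Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. 98 (1989).
\bibitem[BD]{BD} J. Bernstein (r\'edig\'e par P. Deligne), \emph{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[BKV]{BKV} R. Bezrukavnikov, D. Kazhdan and Y. Varshavsky, \emph{On the depth $r$ Bernstein projector}, Selecta Math. 22 (2016).
\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[BT]{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local, I}, Publ. Math. IH\'ES 41 (1972).
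\bibitem[Cas]{Cas} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.
\bibitem[Cha]{Cha} J. Chai, \emph{A note on small theta lift}, arXiv:2604.10421.
\bibitem[Ciu]{Ciu} D. Ciubotaru, \emph{Types and unitary representations of reductive $p$-adic groups}, Invent. Math. 213 (2018); arXiv:1707.06506.
\bibitem[CH]{CH} D. Ciubotaru and X. He, \emph{Cocenters of $p$-adic groups, III: Elliptic and rigid cocenters}, Peking Math. J. 4 (2021); arXiv:1703.00378.
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[Dat]{Dat} J.-F. Dat, \emph{On the $K_0$ of a $p$-adic group}, Invent. Math. 140 (2000).
\bibitem[GS]{GS} W. T. Gan and G. Savin, \emph{On minimal representations definitions and properties}, Represent. Theory 9 (2005).
\bibitem[GSu]{GSu} W. T. Gan and B. Sun, \emph{The Howe duality conjecture: quaternionic case}, Progr. Math. 323, Birkh\"auser, 2017.
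\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016).
\bibitem[HLS]{HLS} M. Harris, J.-S. Li and B. Sun, \emph{Theta correspondences for close unitary groups}, in Arithmetic geometry and automorphic forms, International Press, 2011.
\bibitem[He1]{He1} H. He, \emph{Unitary representations and theta correspondence for type I classical groups}, J. Funct. Anal. 199 (2003).
\bibitem[He2]{He2} H. He, \emph{On matrix-valued square integrable positive definite functions}, arXiv:0905.0169.
\bibitem[II]{II} A. Ichino and T. Ikeda, \emph{On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture}, Geom. Funct. Anal. 19 (2010).
\bibitem[KS]{KS} D. Kazhdan and G. Savin, \emph{The smallest representation of simply laced groups}, Israel Math. Conf. Proc. 2 (1990).
\bibitem[Lan]{Lan} E. Landvogt, \emph{Some functorial properties of the Bruhat--Tits building}, J. Reine Angew. Math. 518 (2000).
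\bibitem[LM]{LM} E. Lapid and Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory 146 (2015).
\bibitem[Li1]{Li1} J.-S. Li, \emph{Singular unitary representations of classical groups}, Invent. Math. 97 (1989).
\bibitem[Li2]{Li2} J.-S. Li, \emph{Theta lifting for unitary representations with nonzero cohomology}, Duke Math. J. 61 (1990).
\bibitem[MaS]{MaS} K. Magaard and G. Savin, \emph{Exceptional $\Theta$-correspondences, I}, Compositio Math. 107 (1997).
\bibitem[MeS]{MeS} R. Meyer and M. Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).
\bibitem[MVW]{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).
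\bibitem[Oh]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).
\bibitem[Ren]{Ren} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es 17, SMF, 2010.
\bibitem[Rod]{Rod} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466, Springer, 1975.
\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[SS]{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).
\bibitem[Var]{Var} S. Varma, \emph{On a result of Moeglin and Waldspurger in residual characteristic 2}, Math. Z. 277 (2014).
\bibitem[Vog]{Vog} D. Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. 120 (1984).
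\bibitem[Wal]{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\end{thebibliography}

\end{document}
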